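# Polynomial-time codes with the optimal scaling exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every discrete memoryless channel, and for the power-constrained Gaussian channel, we construct codes of length $n$ with polynomial-time encoding and iterative decoding, error probability $n^{-a}$ for any fixed $a$, and gap to capacity $O(\log^5 n/\sqrt n)$. On channels of positive dispersion, no code can do better than $\Omega(1/\sqrt n)$. Apart from erasure-type channels, the best previous bound for efficient codes was $n^{-1/2+\alpha}$ for each fixed $\alpha>0$. The proof combines an exact solution of the curve-matching problem of iterative decoding with a decoder that can be analysed for nearly $\sqrt n$ iterations at distance nearly $1/\sqrt n$ from its threshold.

## 1. Introduction

Zhang, Truhachev and Kschischang [1] study spatially coupled product-like codes under an iterative decoder whose messages are statistically dependent. On the binary symmetric channel (BSC), their analysis is asymptotic, assumes away miscorrections, and gives thresholds bounded away from capacity. They name finite-length analysis as the next problem. The underlying question is:

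> At a given block length, how close to capacity can an efficient decoder operate?

We answer this up to a polylogarithmic factor, using a new family of iteratively decoded codes. Logarithms are natural and rates are in nats.

### Previous results

A code family has *scaling exponent* $\mu$ if its gap to capacity is $n^{-1/\mu+o(1)}$.

- For positive dispersion and fixed error probability below $1/2$, the optimal gap is $\Theta(n^{-1/2})$ [2, 3]. On erasure channels, random linear codes attain it with Gaussian elimination.
- Polar codes have a finite scaling exponent [4, 5]. For Arıkan's kernel it lies between $3.579$ and $4.63$ [5, 6].
- Large-kernel polar codes achieve gap $n^{-1/2+\alpha}$ for every fixed $\alpha>0$. This is due to Fazeli, Hassani, Mondelli and Vardy [7] for erasures, to Guruswami, Riazanov and Ye [8] for binary-input symmetric channels, and to Wang and Duursma [9] for all discrete memoryless channels. In [8] the kernel size is exponential in $1/\alpha$, and decoding cost is exponential in the kernel size. Letting $\alpha\to0$ within polynomial time therefore leaves an overhead $n^{\Omega(1/\log\log n)}$ in that bound.
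- For the additive white Gaussian noise (AWGN) channel, the best exponent I know to have been stated is $4.714$, due to Fong and Tan [10].
- Spatially coupled LDPC codes achieve capacity [11], but their exponent of about $3$ is heuristic (see [7]). As noted in [8], polar codes were the only efficiently decodable family proved to have a finite exponent on general channels.

### New results

**Theorem 1.** *Fix a discrete memoryless channel, or an AWGN channel with a per-codeword power constraint, with capacity $\mathsf C>0$. There is a constant $K$ such that, for all $n\ge2$ and $\lambda\ge\log n$, there is a code of length $n$ with average block error probability at most $e^{-\lambda}$ and rate at least*
$$\mathsf C-K\,\frac{\lambda^4\log n}{\sqrt n}.$$
*Encoding and decoding take $\mathrm{poly}(n)$ bit operations. A randomized polynomial-time algorithm produces such a code with probability at least $1-e^{-\lambda}$.*

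The channel parameters are assumed computable in polynomial time. In particular, gap $\epsilon$ is achieved at length $O(\epsilon^{-2}\log^{10}(1/\epsilon))$, so the scaling exponent is exactly $2$.

The codes are nonlinear and are not staircase codes. Their running time is polynomial rather than quasi-linear. For stretched-exponential error probabilities, the tradeoff in [9] remains better.

Theorem 1 follows from a result on linear inverse problems. Let $(w_i,\sigma_i)$, $1\le i\le N$, be independent pairs with known laws, where $w_i$ is real and $\sigma_i$ is side information. Let $g$ be an independent standard Gaussian vector, and define
$$\eta(y,S)=\mathbb E[w\mid \sigma,\ w+g/\sqrt S=y],\qquad \mathrm{mmse}(S)=\mathbb E\|w-\eta(w+g/\sqrt S,S)\|^2 .$$
The map $\eta$ acts coordinatewise.

**Theorem 2.** *For every $c\ge1$ there is a $K$ with the following property. Let $N\ge K$, $N/c\le m\le N$ and $\lambda\ge\log N$, and suppose that*
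$$S\cdot\mathrm{mmse}(S)\le m-K\lambda^4\sqrt N\qquad\text{for all }0<S\le N^{c+2}.\tag{1}$$
*Let $A$ be an $m\times N$ standard Gaussian matrix independent of $(w,\sigma)$. Given $(A,Aw,\sigma)$, an algorithm using polynomially many arithmetic operations and $O(\sqrt N)$ evaluations of $\eta$ outputs $\hat w$ with*
$$\Pr\big(\|w\|^2\le N^c\text{ and }\|\hat w-w\|^2>N^{-c}\big)\le e^{-\lambda}.$$

The condition $S\cdot\mathrm{mmse}(S)<m$ is the asymptotic threshold of Bayesian approximate message passing [12, 13]. Theorem 2 reaches it with only $\tilde O(\sqrt N)$ extra measurements, for arbitrary product priors. See [14, 15] for earlier non-asymptotic analyses of message passing.

**Borrowed ideas.** We use curve matching and area theorems [16, 17], dithered periodic quantization [18], Gaussian conditioning [13, 19], orthogonalized successive decoding [20], and description-length bounds for adaptivity [21]. The main new ingredients are the exact matching in Section 2 and the multi-rate schedule in Sections 4–5.

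## 2. The code

We deduce Theorem 1 from Theorem 2, postponing finite precision to Section 7. Constants in this section depend only on the channel. We may assume that $n$ is large and that $\lambda^4\log n/\sqrt n$ is below a small constant, since otherwise the claim is vacuous.

### Modulation

Let $\Theta$ be uniform on $\mathbb R/\mathbb Z$. We choose a map $\varphi$ from the circle to channel inputs that is constant on each of at most $n^3$ arcs. Let $Y$ be the channel output for input $X=\varphi(\Theta)$, and put $I_\varphi=I(X;Y)$.

For a discrete channel, choose the arc lengths so that $I_\varphi\ge\mathsf C-1/n$.

For the AWGN channel with unit noise and power $P$, put $P'=P(1-K'\sqrt{\lambda/n})$. Let $X$ be distributed as $G\sim\mathcal N(0,P')$, clipped to $[-n,n]$ and rounded toward zero to a multiple of $1/n$. The estimate $P'Y/(1+P')$ of $G$ has mean squared error $P'/(1+P')+O(1/n)$. The Gaussian maximum-entropy bound then gives
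$$I_\varphi=I(G;Y)\ge\mathsf C-O(\sqrt{\lambda/n}).$$
Since $|X|\le|G|$, for large $K'$ the average power of at least $n/2$ independent copies of $X$ exceeds $P$ with probability at most $e^{-10\lambda}$.

### Two profiles

Let $\mathrm{mmse}_{\pm}(s)$ be the minimum mean squared error for a uniform sign observed in Gaussian noise of variance $1/s$. Put
$$\alpha(u)=e^u\,\mathrm{mmse}_\pm(e^u).$$
Then $0\le\alpha\le1$, and the I-MMSE formula [17] gives $\int_{\mathbb R}\alpha=2\log2$.

For a standard normal $g$, let $\Theta_\tau=\Theta+\sqrt\tau g \bmod 1$ and $F(\tau)=I(\Theta_\tau;Y)$. Put
$$\beta(u)=\mathbb E\big(\mathbb E[g\mid\Theta_\tau,Y]\big)^2\in[0,1],\qquad\tau=e^{-u}.$$
If $p_\tau(\theta\mid y)$ is the conditional density of $\Theta_\tau$, then $\mathbb E[g\mid\theta,y]=-\sqrt\tau\,\partial_\theta\log p_\tau(\theta\mid y)$. So $\beta$ is $\tau$ times the conditional Fisher information. De Bruijn's identity on the circle gives $\beta(u)=-2\tau F'(\tau)$.

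We need two tail estimates.

- $F(n)\le I(\Theta;\Theta_n)=O(e^{-n})$.
- $I_\varphi-F(\tau)\le H(X\mid\Theta_\tau)$ and $\Pr(\varphi(\Theta_\tau)\ne X)\le n^3\sqrt\tau$. By Fano's inequality, $F(0+)=I_\varphi$ and $I_\varphi-F(n^{-10})=O(1/n)$.

Hence $\int_{\mathbb R}\beta=2I_\varphi$, and the mass of $\beta$ outside $[-10\log n,10\log n]$ is $O(1/n)$. The same tail bound holds for $\alpha$, because $\mathrm{mmse}_\pm(s)\le\min(1,2e^{-s/2})$.

Choose laws $\pi_\alpha,\pi_\beta$ on that interval, within total variation $O(1/n)$ of the densities $\alpha/(2\log2)$ and $\beta/(2I_\varphi)$ respectively.

### Construction

For suitably large constants $K_1,K_2$, set
$$n'=\lceil K_1\lambda^4\sqrt n\rceil,\quad n_1=n-\lceil K_2n'\log n\rceil,\quad k=\lfloor n_1I_\varphi/\log 2\rfloor,$$
and let $m=n_1+n'$ and $N=k+m$. Fix an integer $c\ge\max(20,1+\mathsf C/\log2)$. The code consists of the following random data.

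- Independent amplitudes $\gamma_1,\dots,\gamma_k$ with $-\log\gamma_j^2\sim\pi_\beta$.
- Independent frequencies $\omega_1,\dots,\omega_{n_1}$ with $\log\omega_i^2\sim\pi_\alpha$.
- Independent dithers $U_1,\dots,U_m$, uniform on $[0,1)$.
- A Gaussian matrix $A=[A_x\ A_z]$, with $A_z$ of size $m\times m$, conditioned on $\mathcal G=\{\|A_z^{-1}A_x\|_F\le n^2\}$. The least singular value bound of [22] gives $\Pr(\mathcal G)\to1$.
- A syndrome $s=A_zz_0$, where $z_0\sim\mathcal N(0,n^{16}\mathrm{Id})$.

Thus the message bits receive the channel's profile, and the channel symbols receive the profile of a bit.

To encode $k$ signs, let $x_j=\pm\gamma_j$ and solve $A_xx+A_zz=s$ for $z$. For $i\le n_1$, transmit
$$X_i=\varphi(\omega_iz_i+U_i\bmod1).$$
On the AWGN channel, transmit zeros instead if these symbols have average power above $P$.

For the remaining $n'$ indices, transmit the integers $\lfloor N^{c+2}z_i+U_i\rfloor$. When $\|z\|\le n^9$, they occupy $O(n'\log n)$ bits; otherwise we count an error. Send these bits in the last $n-n_1$ channel uses with a polynomial-time concatenated code of constant rate and exponentially small error [23]. On the AWGN channel this code uses the inputs $\pm\sqrt P$.

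The decoder first recovers these integers. It then applies Theorem 2 to $w=(x,z)$, for which it knows $Aw=s$, and outputs the signs of the first $k$ coordinates. The side information is:

- $\gamma_j$ for $x_j$;
- $(\omega_i,U_i,Y_i)$ for $z_i$ with $i\le n_1$;
- $U_i$ and the transmitted integer for the other $z_i$.

### Error analysis

Consider first an *ideal model*, in which $A$ is unconditioned, $z\sim\mathcal N(0,n^{16}\mathrm{Id})$ is independent of $(A,x)$, and $s=Aw$. Treat a power violation, a failure of the concatenated code, and $\|w\|>n^9$ as separate error events. Their total probability is $O(e^{-10\lambda})$. What remains is the setting of Theorem 2.

**Lemma 1 (exact matching).** *In the ideal model, $S\cdot\mathrm{mmse}(S)\le n_1+O(1)$ for all $0<S\le N^{c+2}$.*

*Proof.* Write $u=\log S$. A message coordinate contributes $\mathbb E\,\alpha(u+\log\gamma^2)$ to $S\cdot\mathrm{mmse}(S)$.

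For $i\le n_1$, suppose we observe $y=z_i+g/\sqrt S$. The phase $\Theta=\omega_iz_i+U_i \bmod 1$ is uniform, and $\omega_iy+U_i\bmod 1=\Theta_\tau$ with $\tau=\omega_i^2/S$. The estimator $y-\mathbb E[g\mid\Theta_\tau,Y_i]/\sqrt S$ shows that this coordinate contributes at most $1-\mathbb E\,\beta(u-\log\omega^2)$.

The last $n'$ coordinates contribute at most $1$ in total. Therefore
$$S\cdot\mathrm{mmse}(S)\le n_1+\frac{k}{2I_\varphi}(\alpha*\beta)(u)-\frac{n_1}{2\log2}(\beta*\alpha)(u)+O(1).$$
Convolution is commutative and $k\log2\le n_1I_\varphi$, which proves the lemma. ∎

Since $m=n_1+n'$, condition (1) holds with $10\lambda$ in place of $\lambda$ once $K_1$ is large. Also $\gamma_j\ge n^{-5}>N^{-c/2}$. So the error probability in the ideal model is $O(e^{-10\lambda})$.

In the actual ensemble, given $(A,x)$, the vector $z$ is Gaussian with the same covariance and with mean $-A_z^{-1}A_xx$. On $\mathcal G$ this mean has norm at most $n^8$. The likelihood ratio with respect to the ideal law therefore has second moment at most $e$. By Cauchy–Schwarz,
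$$\Pr_{\rm actual}(\text{error})\le\Pr(\mathcal G)^{-1}\sqrt{e\,\Pr_{\rm ideal}(\text{error})}\le e^{-3\lambda}.$$

Include the decoder's random bits in the code description and apply Markov's inequality. The rate is $k\log 2/n\ge\mathsf C-O(\lambda^4\log n/\sqrt n)$. This proves Theorem 1, given Theorem 2 and Section 7.

## 3. Querying a Gaussian matrix

Sections 3–6 prove Theorem 2.

**Outline.** The algorithm grows a subspace that captures more and more of $w$. Each new direction buys a fresh Gaussian observation of $w$. That observation has an unknown gain, and its components along all previously queried directions are missing. To repair it, we need accurate coefficients of $w$ in the current subspace.

We obtain these by updating different groups of rows at different rates. A fraction of about $2^{-j}$ of the rows is updated only every $2^j$ steps. Its observations have few missing directions, so they measure the coefficients that faster groups need. The information lost through delay is equally small for every $j$.

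### Parameters and conventions

Implied constants now depend only on $c$, and $o(1)$ refers to $N\to\infty$. Put $\Lambda=C_0\lambda$ and write the slack in (1) as $K_0\Lambda^4\sqrt N$. We may take $C_0$ and $K_0$ to be large constants. Condition (1) forces $K_0\Lambda^4\le\sqrt N$. Set
$$L=2^\ell\in[\sqrt N/\Lambda^3,\,2\sqrt N/\Lambda^3),\qquad\delta=1/L,\qquad T=\lceil5cL\log N\rceil,$$
$$\varepsilon=N^{-1/4},\qquad\kappa^2=\Lambda\varepsilon^2 .$$
Then $\ell\lesssim\Lambda$, $T\lesssim\Lambda L$, $\delta\asymp\Lambda^3\varepsilon^2$ and $\kappa^2=o(\delta)$.

Let $\nu=N^{-c'}$ for a sufficiently large integer $c'=c'(c)$. To *round* $x$ means to replace it by $\nu\lfloor x/\nu+U\rfloor$, with a fresh uniform $U\in[0,1)$. Rounding errors are negligible in every estimate below, and we omit them.

"With high probability" (whp) means with failure probability $N^{O(1)}e^{-\Lambda}$. We use $N^{O(1)}$ such events, each for the run stopped at the first violation of an earlier one. For large $C_0$, their total failure probability is at most $e^{-\lambda}$. We work on the event $0<\|w\|^2\le N^c$. If $Aw=0$, the algorithm outputs $0$.

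Besides standard Gaussian and Bernstein bounds, we use the following fact.

**(G)** Let $X_q$ be vectors of dimension at most $2N$, each centred Gaussian conditionally on the past, with covariance $\Sigma_q$. Whp,
$$\Big\|\sum_{q\le k}X_q\Big\|^2\lesssim\Lambda\Big(\nu+\sum_{q\le k}\operatorname{tr}\Sigma_q\Big)$$
for all $k$ at which the sum of traces is below a fixed power of $N$.

Indeed, each coordinate of the sum is a time-changed Brownian motion. Apply the maximal inequality at dyadic variances starting from $\nu/N$, and sum over coordinates.

### Blocks

Append $T$ *spare* coordinates to $w$, all known to be zero, and append fresh Gaussian columns to $A$. This does not change $Aw$. The denoiser $\eta$ is zero on spare coordinates.

Partition the rows of $A$ into:

- *blocks* $j=1,\dots,\ell-1$, with $m_j=\lfloor m/2^{j+1}\rfloor$ rows;
- $\lceil T/L\rceil$ *sketches*, with $M=\lceil N/L\rceil$ rows each;
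- *block* $0$, with the remaining $m_0$ rows.

The sketches use $O(\Lambda^4\sqrt N)$ rows. For large $K_0$ we therefore have $m_j\asymp N2^{-j}$ for all $j\ge0$.

Let $B$ be a block with $\mu$ rows. Its *queries* are adaptively chosen orthonormal vectors $p_1,p_2,\dots$. Let $P_q$ be the projection onto the span of the first $q$ queries, and put
$$e_q=P_q^\perp w,\quad d_q=\|e_q\|^2,\quad\bar e_q=e_q/\sqrt{d_q},\quad a_q=\langle p_q,w\rangle,\quad\theta_q=a_q^2/d_{q-1}.$$
In our algorithm $d_q$ is always positive.

Define $\rho_q>0$ and orthonormal vectors $u_q$ as follows. First, $\rho_0u_0=Bw$. For $q\ge1$, $\rho_qu_q$ is the component of $-Bp_q$ orthogonal to $u_0,\dots,u_{q-1}$. The $q$-th *answer*, for $q\ge0$, consists of the rounded value $\hat\rho_q$ of $\rho_q$ and the vector
$$h_q=P_q^\perp\big(\sqrt{1-\nu^2}\,B^{\mathsf T}u_q+\nu g'_q\big),$$
where $g'_q$ is a fresh standard Gaussian vector. The algorithm uses the blocks only through these answers.

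**Lemma 2.** *Conditionally on $(w,\sigma)$ and the past, an answer can be generated as follows. Draw $\chi_q^2$ from the chi-squared law with $\mu-q$ degrees of freedom, and then draw an independent standard Gaussian vector $g_q$. Set*
$$\rho_0=\chi_0\sqrt{d_0},\qquad\rho_q=\chi_q\sqrt{d_q/d_{q-1}},$$
$$h_q=b_qe_q+P_q^\perp g_q-(1-\nu)\langle g_q,\bar e_q\rangle\bar e_q,\tag{2}$$
*where*
$$b_0=\sqrt{1-\nu^2}\,\frac{\chi_0}{\sqrt{d_0}},\qquad b_q=\sqrt{1-\nu^2}\,\frac{\chi_qa_q}{\sqrt{d_qd_{q-1}}}.$$
*In particular, with the convention $1/d_{-1}=0$,*
$$b_q^2=(1-\nu^2)\chi_q^2\,(1/d_q-1/d_{q-1}).\tag{3}$$

*Proof.* Let $E_q=\operatorname{span}(w,p_1,\dots,p_q)$ and $\mathcal U_q=BE_q=\operatorname{span}(u_0,\dots,u_q)$. After answer $q$, expose $B$ on $E_q$ and $B^{\mathsf T}$ on $\mathcal U_q$. By induction and rotational invariance, the unexposed part is a standard Gaussian map $E_q^\perp\to\mathcal U_q^\perp$, independent of everything exposed so far in any block or sketch.

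The component of $p_q$ orthogonal to $E_{q-1}$ has squared norm $1-\theta_q=d_q/d_{q-1}$. This gives the law of $\rho_q$.

The component of $B^{\mathsf T}u_q$ in $E_q^\perp$ is a fresh standard Gaussian. Since $Be_{q-1}\in\mathcal U_{q-1}$ and $e_q=e_{q-1}-a_qp_q$, we have $\langle u_q,Be_q\rangle=a_q\rho_q$. So the component of $B^{\mathsf T}u_q$ along $e_q$ is $(a_q\rho_q/d_q)e_q$. For $q=0$ it is $(\rho_0/d_0)w$.

After adding $\nu g_q'$, the noise has variance $1$ on $E_q^\perp$ and variance $\nu^2$ along $e_q$. This is (2). The component $P_qg_q$ is supplied independently. ∎

From the answers we compute the *readings*
$$\hat d_q=\prod_{r=0}^q\frac{\hat\rho_r^2}{\mu-r},\qquad\hat\theta_q=1-\frac{\hat\rho_q^2}{\mu-q},\qquad\hat a_q=\sqrt{\max(\hat\theta_q,0)\,\hat d_{q-1}}.$$

Block $j$ will receive at most $2T/2^j$ queries. Whp, every answer of block $j$ satisfies
$$\chi_q^2=m_j-q+O(\sqrt{\Lambda m_j}),\qquad|\hat\theta_q-\theta_q|\lesssim\sqrt{\Lambda/m_j},\qquad\hat d_q=(1+O(\varepsilon))d_q.\tag{4}$$
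For the last bound, $\log(\hat d_q/d_q)=\sum_{r\le q}\log(\chi_r^2/(m_j-r))$. Expanding the logarithm and applying Bernstein's inequality bounds this by $O(\sqrt{\Lambda T/N})=O(\varepsilon)$.

Using $|\sqrt x-\sqrt y|\le|x-y|/\sqrt y$ and $\Lambda/(m_j2^j\delta)\lesssim\varepsilon^2$, we deduce that in block $j$
$$a_q>0\ \text{ and }\ \theta_q\gtrsim2^j\delta\quad\Longrightarrow\quad|\hat a_q-a_q|\lesssim\varepsilon\sqrt{d_{q-1}}.\tag{5}$$

## 4. The algorithm

The algorithm builds orthonormal vectors $v_1,v_2,\dots$, one per time step. Put
$$V_t=\operatorname{span}(v_1,\dots,v_t),\qquad D_t=\|P_{V_t}^\perp w\|^2 .$$
For an integer interval $J$, put $V_J=\operatorname{span}(v_s:s\in J)$.

### Intervals

For $0\le i<\ell$, the intervals of *rank* $i$ are $(e-2^i,e]$, where $e$ is a positive multiple of $2^i$. The intervals of rank $\ell$ are the prefixes $(0,e]$, where $e$ is a positive multiple of $L$. Any two of these intervals are nested or disjoint. The *children* of an interval are its maximal proper subintervals in this family. There are at most three.

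An interval with right end $e$ is *due* at time $e$ if it has rank $0$, and at time $e+2^{i+1}$ if it has rank $i\ge1$. At its due time, the algorithm *publishes* an estimate $\hat w_J\in V_J$ of $P_{V_J}w$, with its coordinates in the basis $(v_s)$ rounded. The *current estimate* $\hat w$ is the sum of $\hat w_J$ over the maximal published intervals.

Two facts follow directly from the due times.

**(F1)** At time $t$, the published intervals of rank at least $j$ cover some $(0,t_j]$ with $t-t_j\le3\cdot2^j$, and $t_0=t$. The maximal ones number $O(\ell)$, and their right ends are at least $t-3L$.

**(F2)** Let $J$ have rank $i\ge2$ and right end $e$. Call $[e+2^i,e+2^{i+1})$ its *window*. Throughout the window, all proper subintervals of $J$ are published, and every other published interval is disjoint from $J$. For $1\le j<i$, exactly $2^{i-j}$ intervals of rank $j$ fall due in the window.

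### Rounds

Obtain answer $0$ from every block, and set $t=0$ and $\hat w=0$. Then repeat the following round.

**Step 1.** If the latest reading $\hat d$ of block $0$ is at most $N^{-c}/4$, output $\hat w$.

**Step 2.** For each answer $q\ge 1$ given so far by block $j$, put
$$\hat b_q=\sqrt{m_j}\,\langle p_q,\hat w\rangle\big/\sqrt{\hat d_q\hat d_{q-1}},$$
and put $\hat b_0=\sqrt{m_j/\hat d_0}$. Summing over all answers of all blocks, compute
$$\hat S=\sum_q\hat b_q^2,\qquad\hat y=\hat w+\frac1{\hat S}\sum_q\hat b_q\big(h_q-\hat b_qP_q^\perp\hat w\big),\qquad f=\eta(\hat y,\hat S).$$

**Step 3.** Let $o$ be an unused spare coordinate vector. Query block $0$ with
$$p=\frac1{\sqrt2}\left(\frac{P_{V_t}^\perp f}{\|P_{V_t}^\perp f\|}+o\right).$$
Let $\hat\theta,\hat a$ be the resulting readings, and set $r=\lfloor\hat\theta/\delta\rfloor$. Using a Householder reflection, choose an orthonormal basis $v_{t+1},\dots,v_{t+r}$ of the span of $p$ and $r-1$ further unused spare vectors, with $\langle v_s,p\rangle=1/\sqrt r$ for each $s$.

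**Step 4.** For $s=t+1,\dots,t+r$:

- Publish $\hat w_{\{s\}}=\hat a\,v_s/\sqrt r$, and publish all other estimates due at time $s$ by the rule below.
- Submit to each block $j\ge1$ the new estimates of rank at least $j$, in decreasing order of rank.

To *submit* a vector means to orthonormalize it against the block's earlier queries and query the result. A linearly dependent vector is skipped. At the end of the round, replace $t$ by $t+r$.

The algorithm aborts if $t$ would exceed $T$, if a rounded number exceeds $1/\nu$ in absolute value, or if an operation is undefined. The estimates below show that whp none of these occurs.

### The publication rule

For an interval of rank $1$, add the estimates of its two children.

For $J$ of rank $i\ge2$, put $H_0=V_J$, and for $1\le j<i$ put
$$H_j=\operatorname{span}\{\hat w_{J'}:J'\subsetneq J,\ \operatorname{rank}J'\ge j\},\qquad Z_j=H_{j-1}\cap H_j^\perp .$$
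Then $V_J=Z_1\oplus\dots\oplus Z_{i-1}\oplus H_{i-1}$ orthogonally. We specify each component of $\hat w_J$.

**(a)** The component in $Z_j$ is
$$2^{j-i}\sum_q\frac{P_{Z_j}h_q}{\check b_q},\qquad\check b_q=\frac{\sqrt{m_j}\,\hat a_q}{\sqrt{\hat d_q\hat d_{q-1}}}.$$
The sum is over the answers of block $j$ to the $2^{i-j}$ estimates of rank $j$ submitted in the window of $J$.

**(b)** If $i<\ell$, the component in $H_{i-1}$ is $\sum_{J'}\hat a_{J'}\hat w_{J'}/\|\hat w_{J'}\|$, summed over the two children. Here $\hat a_{J'}$ is the reading obtained when $\hat w_{J'}$ was submitted to block $i-1$.

**(c)** If $i=\ell$, take an unused sketch $G$ and the current estimate $\hat w$ from the preceding time step. The component in $H_{\ell-1}$ is
$$P_{H_{\ell-1}}\big(\hat w+G^{\mathsf T}(Gw-G\hat w)/M\big).$$

### Invariants

We prove by induction on time that, whp, for a constant $C_1$:

**(I1)** $\tfrac12\delta D_{s-1}\le\langle v_s,w\rangle^2\le6\delta D_{s-1}$ for every step $s$.

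**(I2)** $\|\hat w_J-P_{V_J}w\|^2\le C_1\varepsilon^2D_e$ for every published $J$ with right end $e$.

By (I1), $D_t$ changes by a bounded factor over $O(L)$ steps. Together with (F1), the invariants up to time $t$ give
$$\|\hat w-P_{V_t}w\|^2\lesssim\kappa^2D_t.\tag{6}$$
They also show that the latest residual $d^{(j)}$ of block $j\ge1$ satisfies
$$D_t\le d^{(j)}\le D_{t_j}+O(\kappa^2D_t)=(1+O(2^j\delta))D_t.\tag{7}$$
Here we used that the queries of block $j$ lie in $V_t$ and span all published estimates of rank at least $j$.

Between rounds, $d^{(0)}=D_t$ exactly. Indeed, $V_t$ is the orthogonal sum of the span of block $0$'s queries and some spare directions, and the latter are orthogonal to $w$.

## 5. The published estimates are accurate

**Lemma 3.** *Let $J$ have rank $i\ge2$. Suppose (I1) holds up to its due time and (I2) holds before that time. If $C_1$ is large enough, then whp (I2) holds for $J$.*

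*Proof.* Let $e$ be the right end of $J$ and write $D=D_e$. All residuals appearing below are $\asymp D$. Since $\kappa^2=o(\delta)$, the implied constants in this proof do not depend on $C_1$ once $N$ is large.

*Gains.* Consider an estimate $\hat w_{J'}$ of rank $j$, with $1\le j<i$, submitted to block $j$ at a time $s$ relevant to (a) or (b). Then $J'=(s-3\cdot2^j,\,s-2^{j+1}]$, whereas published intervals of higher rank end by $s-2^{j+2}$. So $\hat w_{J'}$ is orthogonal to the block's earlier queries, and the query is $\hat w_{J'}/\|\hat w_{J'}\|$.

By (I1), $\|P_{V_{J'}}w\|^2\asymp2^j\delta D$. By (I2), the error of $\hat w_{J'}$ is of smaller order. Hence $a_q>0$ and $\theta_q\asymp2^j\delta$. Now (4) and (5) give
$$|\hat a_q-a_q|\lesssim\varepsilon\sqrt D,\qquad b_q/\check b_q=1+o(1),\qquad\check b_q^2\asymp N\delta/D.\tag{8}$$

*The component in $H_{i-1}$.* In case (b), the first bound in (8) shows that the squared error is $O(\varepsilon^2D)$.

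In case (c), $\dim H_{\ell-1}\lesssim T/L\lesssim\Lambda$, and $G$ is independent of this subspace and of $x=w-\hat w$. We can write
$$G^{\mathsf T}Gx=\chi^2x+\chi\|x\|\,g^\perp,$$
where $\chi^2$ is chi-squared with $M$ degrees of freedom and $g^\perp$ is standard Gaussian on $x^\perp$. Whp the squared error is $O(\Lambda D/M)=O(\varepsilon^2D)$.

*The components in $Z_j$.* The space $Z_j$ is determined before any answer used in (a) is drawn. By (F2) and the order of submission, at each of those answers the span of block $j$'s queries is the sum of $H_j$ and a space orthogonal to $V_J$. That span is therefore orthogonal to $Z_j$, and (2) gives
$$P_{Z_j}h_q=b_qP_{Z_j}w+\xi_q .$$
Conditionally on the past and on $\check b_q$, the noise $\xi_q$ is a centred Gaussian vector in $Z_j$ with covariance at most the identity.

We have $\dim Z_j\lesssim|J|2^{-j}\lesssim\Lambda2^{i-j}$. By (G) and (8), the noise in (a) has squared norm at most a constant times
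$$\Lambda\cdot2^{j-i}\cdot\dim Z_j\cdot\frac D{N\delta}\lesssim\frac{\Lambda^2LD}N .$$
Summing over $j$ gives $O(\Lambda^3LD/N)=O(\varepsilon^2D)$.

By (8), the bias in (a) is $o(1)P_{Z_j}w$. The sum $w'$ of the children's estimates lies in $H_{i-1}$, so it is orthogonal to every $Z_j$. The total squared bias is thus at most
$$o(1)\sum_j\|P_{Z_j}(w-w')\|^2\le o(1)\|P_{V_J}w-w'\|^2\le o(1)\,C_1\varepsilon^2D .$$

The total squared error is $(O(1)+o(1)C_1)\varepsilon^2D$, which proves the lemma. ∎

## 6. Every round makes progress

We first show that posterior means are stable at typical observations.

**Lemma 4.** *Consider one coordinate. Suppose that under its posterior at $(y,S)$, the variable $X=\sqrt S(w_i-y)$ satisfies $\mathbb Ee^{X^2/4}\le e^\Lambda$. Let $S'=(1+s)S$ with $|s|\le1/20$, and let $u=\sqrt S(y'-y)$. Then under the posterior at $(y',S')$, the variable $X$ has subgaussian norm $O(\sqrt\Lambda+|u|)$. Moreover,*
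$$\sqrt S\,|\eta_i(y',S')-\eta_i(y,S)|\lesssim\Lambda|u|+\Lambda^{3/2}|s|.$$

*Proof.* The new posterior is the old one tilted by $\exp((1+s)uX-sX^2/2)$. Since $\mathbb EX^2\le4\Lambda$, Jensen's inequality bounds the normalizing constant below by $e^{-O(\Lambda+u^2)}$. The exponent of the tilt is at most $X^2/8+O(u^2)$. So the new expectation of $e^{X^2/8}$ is at most $e^{O(\Lambda+u^2)}$, which gives the first claim.

If $|u|\ge\sqrt\Lambda$, both posterior means of $X$ are $O(|u|)$. Otherwise, integrate the derivatives of the mean with respect to $u$ and $s$. These are $(1+s)\operatorname{Var}X=O(\Lambda)$ and $\operatorname{Cov}(X,uX-X^2/2)=O(\Lambda^{3/2})$. ∎

**Lemma 5.** *Suppose the invariants hold at the start of a round that does not stop in Step 1. Then whp $\|w-f\|^2\le(1-4\delta)D_t$.*

*Proof.* Write $D=D_t$, so that $N^{-c}/5\le D\le N^c$. Sums over $q$ run over the $O(T)$ answers of all blocks so far, in chronological order.

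Let $\bar b_q$ be the multiple of $\nu$ nearest to $b_q$, and define
$$\tilde g_q=g_q-(1-\nu)\langle g_q,\bar e_q\rangle\bar e_q+(b_q-\bar b_q)e_q,\qquad\tilde y_q=\bar b_qw+\tilde g_q .$$
Then (2) reads $h_q=P_q^\perp\tilde y_q$. For the analysis only, put
$$S=\sum_q\bar b_q^2,\qquad y^\circ=w+\frac1S\sum_q\bar b_qg_q,\qquad y^*=\frac1S\sum_q\bar b_q\tilde y_q,$$
and let $f^\circ=\eta(y^\circ,S)$ and $f^*=\eta(y^*,S)$.

**Part 1: the total signal strength.** By (3) and (4), the contribution of block $j$ to $S$ telescopes to
$$\frac{m_j+O(T2^{-j}+\sqrt{\Lambda m_j})}{d^{(j)}}.$$
By (7), the delay of block $j$ costs $O(m_j2^j\delta)=O(N\delta)$ in $SD$. Summing over the $\ell$ blocks and accounting for the sketch rows gives
$$SD=m+O(\Lambda^4\sqrt N).\tag{9}$$
For large $K_0$ it follows that $SD\asymp N$ and $N^{-c}\le S\le N^{c+2}$.

**Part 2: the ideal observation.** Each $\bar b_q$ is determined before $g_q$ is drawn. Interpolating with independent Brownian bridges, we can write $\sum_q\bar b_qg_q=\mathcal B(S)$, where $\mathcal B$ is a standard Brownian motion independent of $(w,\sigma)$. Also, $S$ belongs to the set $\nu^2\mathbb Z\cap(0,N^{c+2}]$, which has polynomial size.

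Fix a value of $S$ in this set. The variables $S(w_i-f_i^\circ)^2$ are independent and uniformly subexponential, because each has the form $(g-\mathbb E[g\mid\cdot\,])^2$. The posterior expectation of $e^{S(w_i-y_i^\circ)^2/4}$ has mean $\sqrt2$.

Apply Bernstein's inequality to the former and Markov's inequality to the latter, and take a union bound over $S$ and $i$. Whp, the hypothesis of Lemma 4 holds at $(y_i^\circ,S)$ for every $i$, and
$$S\|w-f^\circ\|^2\le S\,\mathrm{mmse}(S)+O(\sqrt{\Lambda N}).$$

The vector $\tilde g_q-g_q$ is conditionally Gaussian, with negligible mean and covariance of trace at most $1$. So (G) gives $\|y^*-y^\circ\|^2\lesssim\Lambda/S$. Lemma 4 now yields
$$S\|f^*-f^\circ\|^2\lesssim\Lambda^3,\qquad S\|w-f^*\|^2\le S\,\mathrm{mmse}(S)+O(\Lambda^{3/2}\sqrt N).\tag{10}$$
It also yields the following property, for a constant $C_2$.

**(R)** Every coordinate posterior at $(y^*,S)$, after centring, is subgaussian with variance proxy $C_2\Lambda/S$.

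**Part 3: the computed observation is close to the ideal one.** We claim that
$$\|\hat b-\bar b\|^2\lesssim\kappa^2S,\qquad\sum_q\hat b_q^2d_q\lesssim\Lambda N.\tag{11}$$

The queries of one block are orthonormal vectors in $V_t$. By (6), within each block $\sum_q\langle p_q,w-\hat w\rangle^2\lesssim\kappa^2D$. There are three contributions to $\|\hat b-\bar b\|^2$:

- Replacing $a_q$ by $\langle p_q,\hat w\rangle$ contributes $O(\sum_jm_j\kappa^2/D)$, since every $d_q\ge D$.
- Replacing $d$ by $\hat d$ contributes $O(\varepsilon^2S)$.
- Replacing $\chi_q$ by $\sqrt{m_j}$ contributes $O((\ell\Lambda+T^2/N)/D)$.

Each is $O(\kappa^2S)$. For the second bound in (11), block $j$ contributes $O(m_j(1+\kappa^2+\sum_q\theta_q))$, and $\sum_q\theta_q\le\log(d_0/D)\lesssim\Lambda$. This proves (11). Consequently
$$|\hat S/S-1|\lesssim\kappa,\qquad\|\hat b/\hat S-\bar b/S\|\lesssim\kappa/\sqrt S .$$

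Let $\zeta_q=P_q^\perp\tilde g_q$, so that $h_q=\bar b_qe_q+\zeta_q$. Substituting into the definition of $\hat y$ gives
$$\begin{aligned}\hat y-y^\circ={}&-\frac1{\hat S}\sum_q\hat b_q^2P_q(w-\hat w)+\frac1{\hat S}\sum_q\hat b_q(\bar b_q-\hat b_q)e_q\\&+\sum_q\Big(\frac{\hat b_q}{\hat S}-\frac{\bar b_q}S\Big)\zeta_q+\frac1S\sum_q\bar b_q(\zeta_q-g_q).\end{aligned}$$

The first term has norm $O(\kappa\sqrt D)$ by (6). The second has norm $O(\kappa\sqrt{\Lambda D})$ by (11) and Cauchy–Schwarz.

For the other two terms, note that $\zeta_q-g_q$ is conditionally Gaussian, with negligible mean and covariance of trace at most $T+1$. Whp the matrix with columns $g_q$ has operator norm $O(\sqrt N)$, and $\sum_q\|\zeta_q-g_q\|^2\lesssim\Lambda T^2\lesssim N$. So the matrix with columns $\zeta_q$ also has operator norm $O(\sqrt N)$, and the third term has norm $O(\kappa\sqrt D)$. By (G), the fourth has norm $O(\sqrt{\Lambda T/S})=O(\kappa\sqrt D)$.

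Thus $\|\hat y-y^\circ\|^2\lesssim\Lambda\kappa^2D$. Lemma 4 and (10) give
$$S\|f-f^*\|^2\lesssim\Lambda^3\kappa^2N=\Lambda^4\sqrt N.\tag{12}$$

**Part 4: the discrepancy matters only to second order.** The triangle inequality would lose too much here. We show instead that whp
$$\langle f^*-w,\,f-f^*\rangle\le\|f-f^*\|^2+O(\Lambda\sqrt N/S).\tag{13}$$

Define the *record* of the run to be the list of all $\bar b_q$, all $\hat\rho_q$, and the coordinates of all published estimates. It contains $O(T\ell+T^2/L)=O(T\Lambda)$ numbers, each from a set of polynomial size. So there are at most $e^{O(T\Lambda^2)}\le e^{O(\sqrt N)}$ possible records.

Given the record, $\sigma$ and the vectors $\tilde y_q$, one can replay the algorithm without access to $A$ or $w$. Indeed, each query is determined by earlier data, and its answer is $(\hat\rho_q,P_q^\perp\tilde y_q)$. Hence, for a *fixed* record, $f$, $f^*$ and the truth of (R) are functions of $(\sigma,(\tilde y_q))$.

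Fix a record. Let $\mathbb P_0$ be the law under which the $\tilde g_q$ are independent standard Gaussian vectors, independent of $(w,\sigma)$. Under $\mathbb P_0$, the posterior of $w$ given $(\sigma,(\tilde y_q))$ is exactly the product posterior at $(y^*,S)$, whose mean is $f^*$. A Chernoff bound with parameter $2S/(C_2\Lambda)$ gives, for every $x>0$,
$$\mathbb P_0\Big(\text{(R) holds and }\langle f^*-w,f-f^*\rangle>\|f-f^*\|^2+\frac{C_2\Lambda x}{2S}\Big)\le e^{-x}.$$

Under the true law, conditionally on the past and on $\chi_q$, the vector $\tilde g_q$ is standard Gaussian except in one direction. In that direction it has variance $\nu^2$ and mean at most $1$ in absolute value. Its density relative to the standard Gaussian is therefore at most $2/\nu$.

Extend the sequence $(\tilde g_q)$ by fresh Gaussians after the run stops. Then the true law of $(w,\sigma,(\tilde g_q))$ is at most $(2/\nu)^{O(T)}\mathbb P_0$. Take $x$ to be a large constant times $\sqrt N$ and sum over all records. This proves (13).

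**Part 5: conclusion.** Expand $\|w-f\|^2$ around $f^*$ and apply (10), (12) and (13). Then use (1) and (9):
$$S\|w-f\|^2\le S\,\mathrm{mmse}(S)+O(\Lambda^4\sqrt N)\le SD-(K_0-O(1))\Lambda^4\sqrt N .$$
Since $\delta SD\lesssim\Lambda^3\sqrt N$, the lemma follows for large $K_0$. ∎

### Proof of Theorem 2

Assume the invariants hold at the start of a round. Put $x=P_{V_t}^\perp w$ and $f'=P_{V_t}^\perp f$. By Lemma 5,
$$2\langle x,f'\rangle-\|f'\|^2=D_t-\|x-f'\|^2\ge4\delta D_t .$$
Hence $\langle x,f'\rangle>0$, $\|f'\|\ge2\delta\sqrt{D_t}$, and $\langle x,f'\rangle^2/\|f'\|^2\ge4\delta D_t$. The query $p$ of Step 3 therefore has $a>0$ and $2\delta\le\theta\le1/2$.

By (4), $\hat\theta=\theta+o(\delta)$. So $r\ge1$ and $\theta/r\in[\delta/2,3\delta]$. Throughout the round, $\langle v_s,w\rangle^2=\theta D_t/r$ and $D_s\in[D_t/2,D_t]$. This proves (I1) for the round.

Bound (5) gives (I2) for rank $0$, and hence for rank $1$, with a constant independent of $C_1$. Lemma 3 gives (I2) for the higher ranks. This closes the induction.

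If any round is executed, the residual never falls below $N^{-c}/10$. On the other hand, (I1) would give $D_T\le(1-\delta/2)^TN^c<N^{-c}/10$. So the algorithm stops in Step 1 before time $T$. At that point (4) and (6) give
$$\|w-\hat w\|^2=(1+o(1))D_t\le N^{-c}.$$
There are at most $T=O(\sqrt N)$ rounds, each with one evaluation of $\eta$. ∎

## 7. Finite precision

It remains to implement the code with polynomially many bit operations.

*Sampling the code.* The profiles $\alpha$ and $\beta$ are bounded Lipschitz functions given by explicit expectations. They can be tabulated to inverse-polynomial accuracy, which suffices for $\pi_\alpha$ and $\pi_\beta$. The event $\mathcal G$ is enforced by rejection sampling.

*Arithmetic.* A successful run in exact arithmetic uses polynomially many operations on numbers of magnitude at most $2^{\mathrm{poly}(n)}$. Except with exponentially small probability, all divisors and nonzero radicands are at least $2^{-\mathrm{poly}(n)}$. For Step 3 this follows from $\|f'\|\ge2\delta\sqrt{D_t}$. For submitted vectors it holds because their coordinates lie in $\nu\mathbb Z$, so linear dependence and Gram determinants can be computed exactly. For the readings it follows from (4) and (8).

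*The denoiser.* For a message coordinate, $\eta$ is a scaled hyperbolic tangent. For the other coordinates it is a ratio of sums of Gaussian integrals over intervals. On the good event, its argument is within polynomially many standard deviations of the true value. The denominator is then at least $2^{-\mathrm{poly}(n)}$, and polynomially many intervals suffice for polynomially many bits of accuracy.

Each continuous operation therefore amplifies errors by at most $2^{\mathrm{poly}(n)}$, and so does the whole computation.

*Discontinuities.* The discontinuous operations are the roundings, the quantization of the last $n'$ coordinates, and $\varphi$. All are uniformly dithered, so an exponentially small perturbation changes their outcome with exponentially small probability. The decoder's branching depends only on rounded numbers, and its final sign decisions have inverse-polynomial margin.

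Carrying polynomially many bits of every quantity, including the random samples and any real channel outputs, thus reproduces the exact run except with probability $e^{-n}$. This completes the proof of Theorem 1. ∎

## References

1. L. M. Zhang, D. Truhachev, F. R. Kschischang, *Spatially-coupled split-component codes with iterative algebraic decoding*, arXiv:1512.01132.
2. V. Strassen, *Asymptotische Abschätzungen in Shannons Informationstheorie*, Third Prague Conference on Information Theory, 1962.
3. Y. Polyanskiy, H. V. Poor, S. Verdú, *Channel coding rate in the finite blocklength regime*, IEEE Trans. Inf. Theory, 2010.
4. V. Guruswami, P. Xia, *Polar codes: speed of polarization and polynomial gap to capacity*, arXiv:1304.4321.
5. S. H. Hassani, K. Alishahi, R. Urbanke, *Finite-length scaling for polar codes*, IEEE Trans. Inf. Theory, 2014.
6. H.-P. Wang, T.-C. Lin, A. Vardy, R. Gabrys, *Sub-4.7 scaling exponent of polar codes*, arXiv:2204.11683.
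7. A. Fazeli, S. H. Hassani, M. Mondelli, A. Vardy, *Binary linear codes with optimal scaling: polar codes with large kernels*, arXiv:1711.01339.
8. V. Guruswami, A. Riazanov, M. Ye, *Arıkan meets Shannon: polar codes with near-optimal convergence to channel capacity*, arXiv:1911.03858.
9. H.-P. Wang, I. Duursma, *Polar codes' simplicity, random codes' durability*, IEEE Trans. Inf. Theory, 2021.
10. S. L. Fong, V. Y. F. Tan, *Scaling exponent and moderate deviations asymptotics of polar codes for the AWGN channel*, arXiv:1706.02458.
11. S. Kudekar, T. Richardson, R. Urbanke, *Spatially coupled ensembles universally achieve capacity under belief propagation*, IEEE Trans. Inf. Theory, 2013.
12. D. Donoho, A. Maleki, A. Montanari, *Message passing algorithms for compressed sensing*, arXiv:0907.3574.
13. M. Bayati, A. Montanari, *The dynamics of message passing on dense graphs, with applications to compressed sensing*, IEEE Trans. Inf. Theory, 2011.
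14. C. Rush, R. Venkataramanan, *Finite sample analysis of approximate message passing algorithms*, IEEE Trans. Inf. Theory, 2018.
15. G. Li, Y. Wei, *A non-asymptotic distributional theory of approximate message passing for sparse and robust regression*, arXiv:2401.03923.
16. A. Ashikhmin, G. Kramer, S. ten Brink, *Extrinsic information transfer functions: model and erasure channel properties*, IEEE Trans. Inf. Theory, 2004.
17. D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inf. Theory, 2005.
18. P. Boufounos, *Universal rate-efficient scalar quantization*, IEEE Trans. Inf. Theory, 2012.
19. E. Bolthausen, *An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model*, Comm. Math. Phys., 2014.
20. A. Joseph, A. Barron, *Fast sparse superposition codes have near exponential error probability for R < C*, IEEE Trans. Inf. Theory, 2014.
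21. C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth, *Generalization in adaptive data analysis and holdout reuse*, NeurIPS, 2015.
22. A. Edelman, *Eigenvalues and condition numbers of random matrices*, SIAM J. Matrix Anal. Appl., 1988.
23. G. D. Forney, *Concatenated Codes*, MIT Press, 1966.
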